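\documentclass[12pt,journal,letterpaper,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Laplace Spectrum Determines Almost Every Convex Polytope in Dimension Three and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The heat kernel of a space determines its metric, but the eigenvalues alone do not. We prove that for convex polytopes of any dimension $n\ge3$ the failure is exceptional. Almost every convex polytope with $N$ facets is determined up to congruence by its Dirichlet eigenvalues, among all convex polytopes with at most $N$ facets. In $\R^3$ the same holds with vertices in place of facets, that is, for solids bounded by convex triangle meshes. In particular, almost every simplex is determined among simplices by its spectrum.

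No usable formula is known for the wave scattered by a vertex of a general polytope, and the proof does not need one. First, we prove a Poisson relation with exponentially small errors. It shows that the lengths detected by the spectrum are algebraic functions of the polytope. Second, we show that for a generic polytope twice the distance between any two vertices is detected. Here we deform the metric through complex values until the echo between the two vertices becomes a probability, which is positive. Third, we deduce that an isospectral partner depends algebraically on the polytope. A transcendence theorem then splits one heat coefficient into the individual dihedral angles and ridge volumes, from which we recover the polytope.
\end{abstract}

\section{Introduction}

A basic question of spectral geometry and of geometry processing is how much of a shape is recorded by its Laplace-Beltrami operator. Gu, Guo, Luo and Zeng \cite{GGLZ} proved that the cotangent Laplace matrix of a triangulated surface determines the edge lengths up to scale, and they asked for rigidity in every dimension. Their data, the matrix or its heat kernel, include all the eigenvectors on a labelled mesh. Shape fingerprints such as that of \cite{Reuter} keep only the eigenvalues, of a surface or of a solid. Whether this suffices is Kac's question \cite{Kac}. We answer it for generic convex polytopes in all dimensions $n\ge3$. Our operator is the Dirichlet Laplacian itself, so the conjecture of \cite{GGLZ} about the matrix is not addressed here.

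\smallskip
\textbf{Related Works }
There are noncongruent isospectral polygons \cite{GWW}, and isospectral convex domains in dimension four and higher \cite{GW}. In the plane, the spectrum separates triangles \cite{Durso,GM} and non-obtuse trapezoids \cite{HLR}. In higher dimensions, Hezari and Zelditch \cite{HZ} treated generic analytic domains with the symmetries of an ellipsoid. The model for our statement is Wolpert's theorem that a generic hyperbolic surface is determined by its spectrum \cite{Wolpert}. We know of no earlier generic uniqueness theorem for polytopes of dimension at least three, even for tetrahedra.

Lebeau \cite{Lebeau} and Vasy \cite{Vasy} proved propagation of analytic and of smooth singularities on manifolds with corners. Such theorems say where singularities may occur, and our Poisson relation is of this kind. That a diffracted orbit does produce a singularity is known at isolated cone points from computations of its amplitude, see \cite{Hillairet,FHH}. Our substitute for these computations combines exponential weights, as in Davies \cite{Davies}, with the principle behind the microlocal Holmgren theorem of H\"ormander and Kashiwara \cite[Sections 8.5 and 9.6]{Hormander}. The idea of recovering a graph from a variety of unlabelled measurements through Whitney's theorem is due to Gortler, Theran and Thurston \cite{GTT}.

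\smallskip
\textbf{Our Results }
We prove that the Dirichlet spectrum determines almost every convex polytope among those with no more facets, and almost every convex polytope in $\R^3$ among those with no more vertices. The competing polytope need not be generic, nearby, or of the same combinatorial type. The main analytic result is that the spectrum of a generic polytope detects the distance between every pair of vertices.

\smallskip
\textbf{Paper Outline }
Section \ref{sec:overview} states the theorems and proves two lemmas of Fourier analysis. Section \ref{sec:orbits} proves the Poisson relation. Section \ref{sec:chord} treats a single pair of vertices, and Section \ref{sec:polytope} treats the whole polytope. Section \ref{sec:future} lists what remains open.

\section{Preliminaries and Proof Overview}
\label{sec:overview}

\subsection{Polytopes and Spectra}

A \emph{polytope} is a compact convex polyhedron $Q\subset\R^n$ with nonempty interior, where $n\ge3$. Its \emph{facets} and \emph{ridges} are its faces of dimensions $n-1$ and $n-2$. A \emph{chord} is a segment joining two vertices. We write $\Delta\ge0$ for the Dirichlet Laplacian and $\lambda_1\le\lambda_2\le\cdots$ for its eigenvalues.

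Let $|R|$ be the volume of a ridge $R$ and $\theta_R$ its dihedral angle. Fedosov's formula \cite{Fedosov} gives, as $t\to0$,
\begin{equation}
\label{eq:heat}
(4\pi t)^{n/2}\sum_j e^{-t\lambda_j}
=|Q|-\frac{\sqrt{\pi t}}2|\partial Q|
+\frac t6\sum_R|R|\Big(\frac{\pi^2}{\theta_R}-\theta_R\Big)+o(t).
\end{equation}

A polytope with $N$ facets is given by $N$ half-spaces, and one with $N$ vertices by $N$ points. In either parameter space, \emph{almost every} will mean outside a set that is both Lebesgue null and meagre. Our \textbf{Main Theorem} is the following.

\begin{theorem}[Generic Spectral Rigidity]
\label{thm:main}
Let $n\ge3$ and $N\ge n+1$.
\begin{enumerate}
\item[(a)] For almost every polytope $Q\subset\R^n$ with $N$ facets, each polytope with at most $N$ facets and the same Dirichlet spectrum is congruent to $Q$.
\item[(b)] For almost every polytope $Q\subset\R^3$ with $N$ vertices, each polytope with at most $N$ vertices and the same Dirichlet spectrum is congruent to $Q$.
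\end{enumerate}
\end{theorem}

\begin{corollary}
Almost every simplex is determined among all simplices by its spectrum. After the exceptional set in (a) is removed for each $N$, the spectrum is a complete congruence invariant of polytopes with any number of facets.
\end{corollary}

\begin{proof}
For the first claim take $N=n+1$. For the second, apply (a) to whichever of two isospectral polytopes has at least as many facets as the other.
\end{proof}

\subsection{Audible Lengths}

A quantity depending on $h\in(0,1]$ is \emph{tempered} if it is $O(h^{-C})$ for some $C$. It is \emph{negligible} if it is $O(e^{-c/h})$ for some $c>0$. Put $E_j=h^2\lambda_j$ and
\[
\Theta_Q(T,h)=\sum_j\exp\Big(-\frac{iT(E_j-1)}{2h}-\frac{(E_j-1)^2}{8h}\Big).
\]
Since $\lambda_j\ge cj^{2/n}$, this sum is tempered, uniformly for real $T$. We extend $\Theta$ linearly to signed sums of polytopes, such as $Q-Q'$.

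\begin{definition}[Silent and Audible Lengths]
A number $T>0$ is \emph{silent}, with constant $k\in\mathbb N$, if $|\Theta(T',h)|\le ke^{-1/(kh)}$ for all $h$ and all $|T'-T|\le1/k$. It is \emph{audible} if there is no such $k$.
\end{definition}

The audible numbers depend only on the spectrum. They play the role of the analytic singularities of the wave trace. Silence with a fixed constant is a closed condition on $T$ and the polytopes.

\begin{definition}[Orbit]
An \emph{orbit} of $Q$ is a closed unit speed polygonal path in $Q$ such that, at each corner, the jump of the velocity is orthogonal to the smallest face containing that corner.
\end{definition}

An orbit may turn arbitrarily at a vertex, so a chord traversed back and forth is an orbit. Let $F=(F_1,\dots,F_k)$ be the cyclic sequence of faces at the corners of an orbit. The definition says that the orbit is critical for the length when its corners move in the affine hulls of these faces. Length is a convex function of the corners. Hence the orbit has length
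\begin{equation}
\label{eq:min}
m_F(Q)=\inf\Big\{\sum_j|x_{j+1}-x_j| : x_j\in\operatorname{aff}F_j\Big\}.
\end{equation}
For a fixed face lattice and a fixed $F$, this is a semialgebraic function of $Q$.

\subsection{Proof Overview for Main Theorem \ref{thm:main}}

We shall prove that every audible number is the length of an orbit (Theorem \ref{thm:poisson}), and that twice the length of a chord is generically audible (Theorem \ref{thm:chord}). If $Q'$ is isospectral to a generic $Q$, then by (\ref{eq:min}) the vertex distances of $Q$ are algebraic functions of $Q'$. As $Q'$ has no more parameters than $Q$, it is in turn an algebraic function of $Q$. Dihedral angles are transcendental functions, so the last sum in (\ref{eq:heat}) can agree for $Q$ and $Q'$ only term by term.

The following two lemmas will carry silence from real to complex parameters.

\begin{lemma}
\label{lem:packet}
Let $T_0$ be silent for a signed sum of polytopes, and let $a_h$ be holomorphic and uniformly tempered on $|E-1|<1/2$. Then
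\[
\sum_{|E_j-1|\le1/4}\pm\,a_h(E_j)\,e^{-(iT\sqrt{E_j}+(\sqrt{E_j}-1)^2)/h}
\]
is negligible for $T$ near $T_0$. The estimate is uniform when the silence constant, the bounds on $a_h$, and bounds on the number and diameters of the polytopes are fixed.
\end{lemma}

\begin{proof}
Take a smooth cutoff $\chi$ supported in $|E-1|<1/2$ and equal to $1$ for $|E-1|\le1/4$. Set
\[
\varphi(E)=\chi(E)a_h(E)e^{-(iT\sqrt E+(\sqrt E-1)^2-(E-1)^2/8)/h},\qquad
\hat\varphi(T')=\int\varphi(E)e^{iT'(E-1)/2h}dE.
\]
Up to a negligible error, the sum equals $(4\pi h)^{-1}\int\hat\varphi(T')\Theta(T',h)\,dT'$. On the support of $\chi$ we have $(\sqrt E-1)^2\ge(E-1)^2/5$, so $\hat\varphi$ is tempered. The part $|T'-T|\le\delta$ of the integral is therefore negligible for small $\delta$.

For $|T'-T|\ge\delta$, integrate by parts twice in $\hat\varphi$, which gives integrability in $T'$. Then move the part $|E-1|\le1/4$ of the contour to $\im E=y\operatorname{sign}(T'-T)$. There the modulus of the exponential is at most $e^{(Cy^2-\delta y/2)/h}$. For a small fixed $y>0$ this is negligible, and so are the other parts of the contour.
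\end{proof}

\begin{lemma}
\label{lem:holmgren}
Let $\Gamma\subset\R^2$ be a closed sector of angle in $(0,\pi)$. Let $f_h$ be holomorphic near $\{z\in\C^2:|z|\le r,\ \im z\in\Gamma\}$ and uniformly tempered on this set. Suppose that
\[
\hat f_h(\xi)=\int_{x\in\R^2,\,|x|\le r}f_h(x)e^{-(|x|^2+i\langle x,\xi\rangle)/h}dx
\]
is negligible, uniformly for $\xi$ near $0$. Then $f_h$ is uniformly negligible on some open ball on which $\im z$ is interior to $\Gamma$.
\end{lemma}

\begin{proof}
Use linear coordinates in which $\Gamma$ is the positive quadrant, and dual coordinates for $\xi$. Write $z^2$ for the complex quadratic form extending the original $|x|^2$. With negligible error we may take the domain of integration to be a small square $|x_j|\le r'$. Let $\hat f_h$ be negligible for $\max|\xi_j|\le\delta$. It is also negligible when some $\xi_j\le-\delta/4$, because shifting $x_j$ by $iy$ produces a factor $e^{(Cy^2-\delta y/4)/h}$. Hence it is negligible on the half-plane $\xi_1+\xi_2\le\delta/2$.

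Apply Cauchy's formula on the product of the rectangles $|\re w_j|\le r'$, $0\le\im w_j\le r'$ to the function $f_h(w)\exp\big((-w^2+iL\sum_j(w_j-z_j))/h\big)$. If $L$ is a large constant and $z$ is near $0$, only the real square gives a contribution that is not negligible. On it use
\[
\frac{e^{iL(w_j-z_j)/h}}{w_j-z_j}=\frac ih\int_{-L}^\infty e^{-i(w_j-z_j)\xi_j/h}d\xi_j .
\]
We obtain, up to a negligible error,
\[
f_h(z)e^{-z^2/h}=(2\pi h)^{-2}\int_{\xi_1,\xi_2\ge-L}e^{i\langle z,\xi\rangle/h}\hat f_h(\xi)\,d\xi .
\]
Take $z=(iy,iy)$ with $y>0$ small. The compact part $\xi_1+\xi_2\le\delta/2$ of the integral is negligible. The rest is at most a tempered multiple of $e^{-\delta y/2h}$. The factor $e^{z^2/h}$ has modulus at most $1$. The exponential decay persists for $z$ sufficiently near $(iy,iy)$.
\end{proof}

\section{Closed Orbits}
\label{sec:orbits}

In this section we show that only orbits can be heard, and that what is heard depends only on a neighborhood of them. We use the dilation symmetry of the tangent cones. For $p\in Q$, let $r_p$ be the distance from $p$ to the nearest facet hyperplane that does not contain $p$. In the open ball $B(p,r_p)$, the polytope agrees with its tangent cone at $p$.

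Fix an integer $M\ge4$. Put $\tau=T/M$, $P=h^2\Delta$ and
\[
V=\exp\Big(-\frac{i\tau(P-1)}{2h}-\frac{(P-1)^2}{8Mh}\Big),\qquad g_q(x)=e^{-|x-q|^2/h}\quad(q\in\R^n).
\]
Then $\|V\|\le1$, the trace norm of $V$ is tempered, and
\begin{equation}
\label{eq:slices}
\Theta_Q(T,h)=\Tr V^M=(\pi h)^{-nM/2}\int_{\R^{nM}}\Tr(g_{q_1}V\cdots g_{q_M}V)\,dq .
\end{equation}

We have $V=v(h\sqrt\Delta)$ with $v$ even and entire. For real $\omega$ and small real $y$,
\[
|v(\omega+iy)|\le\exp\big((\tau|y|+Cy^2-c(\omega^2-1)^2)/h\big).
\]
Write $V=\int\hat v(t)\cos(t\sqrt\Delta)\,dt$. A shift of contour shows that the part $|t|\ge2\tau$ is negligible. By the finite propagation speed of waves, up to an error of negligible norm, $V$ moves supports by at most $2\tau$ and depends only on the domain within that distance of the support.

\begin{lemma}
\label{lem:three}
Suppose that $|q-p|+4\tau<r_p$. Then $\|g_{q_-}Vg_qVg_{q_+}\|$ is negligible, locally uniformly in $q_-,q,q_+,\tau$, unless
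\begin{equation}
\label{eq:three}
|q_--p|^2-2|q-p|^2+|q_+-p|^2=2\tau^2 .
\end{equation}
\end{lemma}

\begin{proof}
By finite propagation speed we may replace $Q$ by its tangent cone at $p$. Take $p=0$. The Dirichlet heat kernel of a cone is given in polar coordinates by \cite[Lemma 1]{BS}
\[
K_s(x,x')=\frac{(rr')^{1-n/2}}{2s}e^{-(r^2+r'^2)/4s}\sum_j I_{\nu_j}\Big(\frac{rr'}{2s}\Big)\phi_j(x/r)\phi_j(x'/r'),
\]
where the $I_{\nu_j}$ are Bessel functions and the $\phi_j$ are the eigenfunctions of the spherical cross-section. Thus, for $c>0$,
\[
K_{cs}(x,cx')=c^{-n/2}e^{-((1/c-1)|x|^2+(c-1)|x'|^2)/4s}K_s(x,x').
\]
Put $U(t)=e^{-itP/2h}$, and let $e(\alpha)$ denote multiplication by $e^{i\alpha|x|^2/2h}$. Continue the last identity to imaginary $s$ and dilate the middle variable. For $t_1,t_2>0$ this gives
\begin{equation}
\label{eq:dilate}
U(ct_1)g_qU(ct_2)=e\Big(\frac{1-c}{ct_1}\Big)U(t_1)\,g_q(cx)\,e\Big(\frac{c-1}{t_1}+\frac{c-1}{t_2}\Big)U(t_2)\,e\Big(\frac{1-c}{ct_2}\Big).
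\end{equation}
Moreover $V=\int a(t)U(t)\,dt$, where $a(t)=(M/2\pi h)^{1/2}e^{(it-M(t-\tau)^2)/2h}$.

Let $S(c,t_1,t_2)$ be the right side of (\ref{eq:dilate}), and set
\[
B(c)=c^2\iint_{[\tau/2,2\tau]^2}a(ct_1)a(ct_2)\,g_{q_-}S(c,t_1,t_2)g_{q_+}\,dt_1dt_2 .
\]
Because of the Gaussian factors, $B(c)$ extends holomorphically to a fixed complex disc about $1$, with norm $O(e^{C/h})$. For real $c$ in this disc, $B(c)-g_{q_-}Vg_qVg_{q_+}$ is negligible. By the two-constants theorem, it is negligible on a smaller complex disc.

Take $c=1+i\theta$. The operators $U(t_j)$ are still unitary, and we bound each of the other factors by its supremum. The suprema are attained within $O(\theta)$ of $t_j=\tau$ and of the centers $q_-,q,q_+$. Hence $\|B(c)\|$ is at most a tempered multiple of
\[
\exp\frac1h\Big(\frac{\theta}{2\tau}\big(|q_-|^2-2|q|^2+|q_+|^2-2\tau^2\big)+C\theta^2\Big).
\]
If (\ref{eq:three}) fails, this is negligible for a small $\theta$ of the appropriate sign.
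\end{proof}

\begin{theorem}[Poisson Relation]
\label{thm:poisson}
If $Q$ has no orbit of length $T$, then $T$ is silent for $Q$. If $Q$ and $Q'$ agree near a compact set that contains all their orbits of length $T$, then $T$ is silent for $Q-Q'$.
\end{theorem}

\begin{proof}
Call a cyclic sequence $q_1,\dots,q_M\in Q$ a \emph{chain} if $|q_{j+1}-q_j|\le2\tau$, and if (\ref{eq:three}) holds for $q_{j-1},q_j,q_{j+1}$ whenever $|q_j-p|+4\tau<r_p$. The chains form a compact set. Near any other point the integrand of (\ref{eq:slices}) is negligible, by finite propagation speed and Lemma \ref{lem:three}. It also has Gaussian decay at infinity. So, up to a negligible error, we may integrate over any neighborhood of the set of chains. This is uniform under small changes of $T$.

Consider chains with $M\to\infty$. After linear interpolation, a subsequence converges uniformly to a $T$-periodic Lipschitz path $\gamma$ in $Q$. By (\ref{eq:three}),
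\begin{equation}
\label{eq:affine}
|\gamma(t)-p|^2-t^2\ \text{ is affine in $t$ on every interval on which }\gamma(t)\in B(p,r_p).
\end{equation}
Taking $p=\gamma(t_0)$ gives $|\gamma(t)-\gamma(t_0)|=|t-t_0|$ for $t$ near $t_0$. Thus $\gamma$ has unit speed and is straight on each side of every $t_0$. By compactness it has finitely many corners. Now subtract (\ref{eq:affine}) for $p$ and for a nearby point $p'$ of the smallest face containing $p$. We find that $\langle\gamma(t),p'-p\rangle$ is affine near $t_0$. Therefore $\gamma$ is an orbit of length $T$.

Under the first hypothesis there are consequently no chains when $M$ is large. Under the second, for large $M$ the two polytopes agree within distance $5\tau$ of every chain of either. Near these chains the factors $g_{q_j}^{1/2}Vg_{q_{j+1}}^{1/2}$ for $Q$ and $Q'$ differ negligibly, and so do the traces of their products.
\end{proof}

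\section{A Single Chord}
\label{sec:chord}

A polytope is in \emph{general position} if no two chords are parallel and no edge is orthogonal to a chord. Every polytope has arbitrarily close projective images in general position. Throughout this section, $Q$ is in general position and $[v,w]$ is a chord of length $\ell$.

\subsection{Real Deformations}

Choose coordinates $(x,y)\in\R\times\R^{n-1}$ with $v=(0,0)$ and $w=(\ell,0)$. The tangent cone at the midpoint of the chord is $\R\times Y$, for a convex polyhedral cone $Y$. Near the chord, $Q$ is given by
\[
y\in Y,\qquad a_0(y)\le x\le\ell-a_1(y),
\]
where $a_0,a_1$ are convex, piecewise linear and positively homogeneous. Since $v$ and $w$ are vertices, there are linear forms $l_i$ with $a_i-l_i>0$ on $Y\setminus\{0\}$. Put $\eta_i=\epsilon(a_i-l_i)$, with $\epsilon>0$ so small that $|\nabla\eta_i|\le1$. Fix constants such that
\[
A\ge1,\qquad a_i\le A\eta_i,\qquad K=6A,\qquad 0<\delta<\tfrac1{10},\qquad K\delta+4\delta^2\le\tfrac14 .
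\]

Let $Y_\rho$ be the interior of $Y\cap[-\rho,\rho]^{n-1}$. The number $\rho>0$ will be small, depending only on the data just chosen. Define a long prism, its two ends, and three shorter prisms by
\begin{gather*}
D=(-\ell,2\ell)\times Y_\rho,\qquad B_0=D\cap\{x\le a_0(y)\},\qquad B_1=D\cap\{x\ge\ell-a_1(y)\},\\
D_0=D\setminus B_0,\qquad D_1=D\setminus B_1,\qquad D_{01}=D_0\cap D_1 .
\end{gather*}
Take a smooth $\chi:\R\to[0,1]$ supported in $(-\ell/2,\ell/2)$ and equal to $1$ on $[-\ell/4,\ell/4]$. Set
\[
\psi=-\chi(x)\eta_0(y)+\chi(x-\ell)\eta_1(y),\qquad X=x+\beta\psi,\qquad J=\partial_xX=1+\beta\,\partial_x\psi .
\]
Note that $|\nabla_y\psi|\le1$ and $\partial_x\psi=O(\rho)$. For $-\delta<\beta<3A$ and $s>0$, the map $(x,y)\mapsto(X,sy)$ is bi-Lipschitz. Denote the images of the prisms by $D(\beta,s)$, $D_0(\beta,s)$, and so on. The map replaces $a_i$ by $a_i-\beta\eta_i$ and rescales $y$. For small $|\beta|$ the images are interiors of convex polytopes with constant face lattices. We shall study the signed sum
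\[
\mathcal D(\beta,s)=D(\beta,s)-D_0(\beta,s)-D_1(\beta,s)+D_{01}(\beta,s).
\]

For $(\beta,s)$ near $(0,1)$ there is a projective image $Q(\beta,s)$ of $Q$ that agrees with $D_{01}(\beta,s)$ near the chord. Indeed, for linear forms $k,k'$, the map
\[
(x,y)\mapsto\frac{(x+k(y),\,s'y)}{1+k'(y)}
\]
fixes the $x$-axis pointwise, and its derivative at $(x_0,0)$ is $(x,y)\mapsto(x+k(y)-x_0k'(y),s'y)$. It has the required effect on both tangent cones if
\[
s'=\frac{s}{1-\epsilon\beta},\qquad k=\frac{\epsilon\beta\, l_0}{1-\epsilon\beta},\qquad k-\ell k'=-\frac{\epsilon\beta\, l_1}{1-\epsilon\beta}.
\]

\begin{lemma}
\label{lem:compare}
For $(\beta,s)$ near $(0,1)$ and outside a meagre set, $2\ell$ is silent for $Q(\beta,s)-\mathcal D(\beta,s)$.
\end{lemma}

\begin{proof}
Fix one of the five polytopes, a sequence $F$ of its faces, and $\beta$. Suppose that at $s=s_0$ there is an orbit of type $F$ and length $2\ell$ with a segment not parallel to the $x$-axis. Contracting $y$ shortens this path, so $m_F<2\ell$ for all $s<s_0$. By (\ref{eq:min}) there is at most one such $s_0$. The corresponding set of $(\beta,s)$ is semialgebraic, and hence nowhere dense. Discard these countably many sets.

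Every remaining orbit of length $2\ell$ runs back and forth on a line parallel to the $x$-axis, between two faces orthogonal to that line. In $Q(\beta,s)$, general position forces this segment to be $[v,w]$. The prisms $D$, $D_0$ and $D_1$ are too long to have such an orbit. In $D_{01}(\beta,s)$ the orbit lies over a point $y$ at which the height
\[
\ell-a_0(y)-a_1(y)+\beta(\eta_0(y)+\eta_1(y))
\]
equals $\ell$. For $y\ne0$ the height is strictly increasing in $\beta$. Hence a given pair of faces that both meet the line over some $y\ne0$ can be orthogonal to it, at distance $\ell$, for at most one $\beta$. Discard these finitely many values, and apply Theorem \ref{thm:poisson}.
\end{proof}

\subsection{Complex Deformations}

Fix $\sigma\in[1/2,2]$ and impose $s^2=\sigma+K\beta$. For real $\beta\in(-\delta,3A)$ and $\re\kappa>0$, put $b=\kappa\beta$ and
\[
I(\kappa,b)=\sum\pm\,(\lambda_j+\kappa^2)^{-n-1},
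\]
where the sum is over the signed spectrum of $\mathcal D(\beta,s)$. We continue this function to the open set
\[
W=\{(\kappa,b)\in\C^2:\ \re\kappa>0,\ \ -\delta\re\kappa<\re b<3A\re\kappa,\ \ |\im b|<\delta|\kappa|\}.
\]
On $W$ the number $\beta=b/\kappa$ is bounded. Consider the complex metric $G=dX^2+s^2dy^2$ on $D$, and the bilinear form
\[
\mathfrak q(u,u')=\frac1\kappa\int_D\big(G^{-1}(du,du')+\kappa^2uu'\big)J\,dx\,dy,\qquad u,u'\in H=H^1_0(D).
\]
For real $\beta$ it is a constant multiple of the pulled back form of $\Delta+\kappa^2$.

\begin{lemma}
\label{lem:coercive}
If $\rho$ is small, then $G$ is nondegenerate on $W$, and for $\vartheta\in\{-1,0,1\}$ we have
\[
\re\mathfrak q(e^{-\vartheta\kappa X}u,\,e^{\vartheta\kappa X}\bar u)\ge c\,\frac{\re\kappa}{|\kappa|^2}\,\|u\|_{H^1}^2 .
\]
\end{lemma}

\begin{proof}
We first show that $\Sigma=\kappa G/J$ satisfies $\re\Sigma\ge c\re\kappa$. Let $t=\re b/\re\kappa$. Since $|\kappa|^2\im\beta=\im b\re\kappa-\re b\im\kappa$, we have
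\begin{equation}
\label{eq:imbeta}
|\kappa|\,|\im\beta|\le(\delta+|t|)\re\kappa .
\end{equation}
Evaluate $\Sigma$ on a real vector $(p,q)$, and put $\zeta=\langle\nabla_y\psi,q\rangle$, so that $|\zeta|\le|q|$. The value is $\kappa\big((Jp+\beta\zeta)^2+s^2|q|^2\big)/J$. If $J$ is replaced by $1$, its real part becomes
\[
\re\kappa\,\big((p+t\zeta)^2+(\sigma+Kt)|q|^2\big)-\frac{|\kappa|^2(\im\beta)^2}{\re\kappa}\zeta^2
\ \ge\ \re\kappa\,\big((p+t\zeta)^2+\tfrac14|q|^2\big).
\]
Here we used (\ref{eq:imbeta}) and the inequality $\sigma+Kt-(\delta+|t|)^2\ge1/4$ for $-\delta\le t\le3A$. Restoring $J$ adds $\kappa$ times a holomorphic function of $\beta$ that is real for real $\beta$ and is $O(\rho)(p^2+|q|^2)$. By (\ref{eq:imbeta}), the real part changes by $O(\rho)\re\kappa\,(p^2+|q|^2)$. This proves the claim.

Since $\|\Sigma\|\le C|\kappa|$, it follows that $\re\Sigma^{-1}\ge c\re\kappa/|\kappa|^2$. It also follows that $\kappa J=\Sigma(\partial_x,\partial_x)$ has positive real part. Finally, $G^{-1}dX=J^{-1}\partial_x$ and $G^{-1}(dX,dX)=1$. Therefore
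\[
\mathfrak q(e^{-\vartheta\kappa X}u,e^{\vartheta\kappa X}\bar u)
=\int_D\Sigma^{-1}(du,d\bar u)+\vartheta(\bar u\,\partial_xu-u\,\partial_x\bar u)+(1-\vartheta^2)\kappa J|u|^2 .
\]
The middle term is purely imaginary. The Poincar\'e inequality completes the proof.
\end{proof}

\begin{lemma}
\label{lem:upper}
The function $I$ extends holomorphically to $W$. For $\re\kappa\ge1$ it satisfies
\[
|e^{2\ell\kappa}I(\kappa,b)|\le C|\kappa|^C\exp\big(C\max(0,\,A\re\kappa-\re b)\big).
\]
\end{lemma}

\begin{proof}
Write $Z$ for any bound of the form on the right. Let $H_0,H_1,H_{01}\subset H$ consist of the functions vanishing on $B_0$, on $B_1$, and on both. On $H$ and on these subspaces, solve $\mathfrak q(u,u')=\kappa^{-1}\int fu'J$ for $u$, with $u'$ ranging over the same space. By Lemma \ref{lem:coercive} and the Lax-Milgram theorem, this defines operators $R,R_0,R_1,R_{01}:f\mapsto u$ that depend holomorphically on $(\kappa,b)$. For real $\beta$ they are the four Dirichlet resolvents.

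Introduce the norms $\|u\|_\pm=\|e^{\pm\kappa X}u\|_{H^1}$ on $H$. The inclusion $H\subset L^2(D)$ belongs to the Schatten class of order $n+1$. By Lemma \ref{lem:coercive}, the four operators belong to this class on $H$, with Schatten norm at most $C|\kappa|^C$ for either of the two norms. Thus
\[
I=\Tr\big(R^{n+1}-R_0^{n+1}-R_1^{n+1}+R_{01}^{n+1}\big)
\]
gives the holomorphic extension.

Let $\Pi_iu\in H$ equal $u$ on $B_i$ and be $\mathfrak q$-orthogonal to $H_i$. Let $\Lambda_iu\in H$ equal $u$ on $B_i$, vanish on $B_{1-i}$, and be $\mathfrak q$-orthogonal to $H_{01}$. Uniqueness of solutions gives
\[
R_i=(1-\Pi_i)R,\qquad R_{01}=(1-\Lambda_0-\Lambda_1)R,\qquad \Pi_i-\Lambda_i=\Lambda_{1-i}\Pi_i .
\]
Hence $R-R_0-R_1+R_{01}=(\Lambda_1\Pi_0+\Lambda_0\Pi_1)R$. Replace the coefficient $\kappa^2$ in $\mathfrak q$ by $\kappa^2+\mu$, with $\mu$ small. Then $\Pi_i$ becomes $(1+\mu R_i)^{-1}\Pi_i$, and $\Lambda_i$ becomes $(1+\mu R_{01})^{-1}\Lambda_i$. Comparing coefficients of $\mu^n$ gives
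\begin{equation}
\label{eq:factor}
I=\sum_{i+j+k=n}\Tr\big(R_{01}^i\Lambda_1R_0^j\Pi_0R^{k+1}\big)+\Tr\big(R_{01}^i\Lambda_0R_1^j\Pi_1R^{k+1}\big).
\end{equation}

A reflection in $x$ and a cutoff extend the restriction to $B_i$ of any element of $H$, with controlled norm, to an element of $H$ vanishing on $B_{1-i}$. Apply this to $e^{\pm\kappa X}u$ and use Lemma \ref{lem:coercive}. We get
\[
\|\Pi_iu\|_\pm+\|\Lambda_iu\|_\pm\le C|\kappa|^C\|e^{\pm\kappa X}u\|_{H^1(B_i)} .
\]
On $B_0$ we have $\re(\kappa X)\le(A\re\kappa-\re b)\eta_0$. On $B_1$ we have $\re(\kappa(\ell-X))\le(A\re\kappa-\re b)\eta_1$. Consequently
\[
\|\Pi_0u\|_++\|\Lambda_0u\|_+\le Z\|u\|_-,\qquad
\|\Pi_1u\|_-+\|\Lambda_1u\|_-\le Ze^{-2\ell\re\kappa}\|u\|_+ .
\]
Estimate the first product in (\ref{eq:factor}) as an operator on $(H,\|\cdot\|_-)$, and the second on $(H,\|\cdot\|_+)$. Each contains $n+1$ resolvents, so each has trace norm at most $Ze^{-2\ell\re\kappa}$.
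\end{proof}

\begin{lemma}
\label{lem:lower}
The quantity $e^{2\ell/h}I(1/h,2A/h)$ is not negligible.
\end{lemma}

\begin{proof}
Here $\beta=2A$ is real, so the four domains are Euclidean, though possibly not convex. Let $\mathcal Z(t)$ be their signed heat trace. By the Feynman-Kac formula and inclusion-exclusion, $(4\pi t)^{n/2}\mathcal Z(t)$ is the integral, over starting points, of the probability that a Brownian bridge stays in $D(\beta,s)$ and leaves both $D_0(\beta,s)$ and $D_1(\beta,s)$. In particular $\mathcal Z\ge0$.

Fix a small $\varepsilon>0$. Over an interior point of the cross-section sufficiently near $0$, take the loop that runs from $x=-\varepsilon$ to $x=\ell+\varepsilon$ and back. All loops uniformly close to it have the property above. Schilder's lower bound \cite{DZ} gives $\mathcal Z(t)\ge e^{-(2\ell+5\varepsilon)^2/4t}$ for small $t$. Therefore, for large real $\kappa$,
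\[
I(\kappa,2A\kappa)=\frac1{n!}\int_0^\infty t^ne^{-\kappa^2t}\mathcal Z(t)\,dt\ge e^{-(2\ell+6\varepsilon)\kappa}.
\]
Since $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\begin{theorem}[Audible Chords]
\label{thm:chord}
There are projective images of $Q$, arbitrarily close to $Q$, for which twice the length of the chord corresponding to $[v,w]$ is audible.
\end{theorem}

\begin{proof}
Suppose that $2\ell$ is silent for all $Q(\beta,s)$ with $(\beta,s)$ near $(0,1)$. By Lemma \ref{lem:compare} and Baire's theorem, $2\ell$ is silent for $\mathcal D(\beta,s)$, with one constant, on an open set as close to $(0,1)$ as we wish. Pick $(\beta_0,s_0)$ in this set with $|\beta_0|<\delta/2$ and $\sigma=s_0^2-K\beta_0\in[1/2,2]$. Define
\[
f_h(z)=e^{2\ell\kappa}I(\kappa,\kappa\beta),\qquad z=(\omega-1,\beta-\beta_0),\qquad\kappa=1-i\omega/h .
\]
Let $\Gamma=\{(y_1,y_2):\frac32Ay_1\le y_2\le\frac52Ay_1\}$. For $\im z=(y_1,y_2)$ we have
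\[
\re\kappa=1+y_1/h,\qquad \re b=\re\beta\,\re\kappa+y_2\re\omega/h .
\]
If $|z|\le\delta/2$ and $\im z\in\Gamma$, it follows that $(\kappa,b)\in W$ and $A\re\kappa-\re b\le2A-Ay_1/4h$. By Lemma \ref{lem:upper}, $f_h$ is holomorphic and tempered there.

We check the remaining hypothesis of Lemma \ref{lem:holmgren}. Fix a real $\beta$ near $\beta_0$ and integrate in $\omega$ first. Up to bounded factors and a negligible error, this integral is
\[
\int_\R e^{-((\omega-1)^2+iT\omega)/h}\sum\pm\,\frac{h^{2n+2}}{(E_j-(\omega+ih)^2)^{n+1}}\,d\omega,\qquad T=2\ell+\xi_1 .
\]
Move the contour to $\im\omega=-T/2$, where the integral is negligible. We cross poles at $\omega=\pm\sqrt{E_j}-ih$. The residues with the minus sign, and those with $|E_j-1|>1/4$, have a negligible sum. The others form a sum of the type in Lemma \ref{lem:packet}. It is negligible, uniformly for $\beta$ near $\beta_0$ and $\xi_1$ near $0$. So Lemma \ref{lem:holmgren} applies.

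Now consider the holomorphic functions
\[
(\kappa,b)\mapsto e^{2\ell\kappa/h}I(\kappa/h,b/h)\qquad\text{on}\qquad W_+=W\cap\{\re b>A\re\kappa\}.
\]
We have just shown that they are negligible on a fixed ball in $W_+$. By Lemma \ref{lem:upper} they are tempered on compact subsets of $W_+$. The set $W_+$ is connected, so the three circles theorem, applied along a chain of balls, makes them negligible at every point of $W_+$. At the point $(1,2A)$ this contradicts Lemma \ref{lem:lower}.
\end{proof}

\section{Convex Polytopes}
\label{sec:polytope}

We now compare two whole polytopes. The first subsection applies to both parts of Theorem \ref{thm:main}.

\subsection{Isospectral Families}

Normalize a labelled polytope by choosing affinely independent vertices $v_0,\dots,v_n$, placing $v_0$ at the origin, and placing $v_j$ in $\R^j$ with positive last coordinate. The normalized polytopes with at most $N$ facets, or with at most $N$ vertices in case (b), form finitely many connected semialgebraic analytic manifolds, on each of which the face lattice is constant and the vertices are analytic. We call these manifolds \emph{families}. Their dimension is at most $d=nN-n(n+1)/2$.

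We may arrange that each family of dimension $d$ consists of simple polytopes in case (a) and of simplicial polytopes in case (b), and that it contains, after normalization, all small perturbations of its members. Call such a family \emph{full}. Almost every polytope lies in a full family.

\begin{lemma}
\label{lem:algebraic}
Let $U$ be a nonempty open subset of a full family. Let $\Phi$ be an analytic map from $U$ to a family $\mathcal S'$, such that $\Phi(Q)$ is isospectral to $Q$ for all $Q\in U$. Then $\mathcal S'$ is full, and on some nonempty open subset $\Phi$ is a semialgebraic diffeomorphism onto an open set.
\end{lemma}

\begin{proof}
Fix a chord, of length $\ell(Q)$. The set of $Q\in U$ for which $2\ell(Q)$ is silent with constant $k$ is closed. It has empty interior by Theorem \ref{thm:chord}. Hence $2\ell(Q)$ is audible outside a meagre set. There, by Theorem \ref{thm:poisson} applied to $\Phi(Q)$,
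\[
2\ell(Q)=m_F(\Phi(Q))
\]
for one of countably many sequences $F$. Each such equation defines a semianalytic set, so one of them holds on an open set. Repeat this for every chord.

The vertex distances determine a normalized polytope semialgebraically. Thus $Q=\Psi(\Phi(Q))$ on an open set, with $\Psi$ semialgebraic. In particular $\Phi$ is injective there, so it has rank $d$ somewhere. Then $\dim\mathcal S'=d$, and near that point $\Phi$ is the inverse of $\Psi$.
\end{proof}

\begin{lemma}
\label{lem:angles}
On any nonempty open subset of a full family, the dihedral angles are linearly independent modulo constants.
\end{lemma}

\begin{proof}
Suppose that $\sum c_R\theta_R$ is constant. In case (a), the angle between facets $i$ and $j$ is $\pi$ minus the spherical distance between their unit normals $u_i,u_j$. The relation continues analytically to all $N$-tuples of unit vectors with no two parallel, which form a connected set because $n\ge3$. It then extends by continuity to all tuples. Choose one with $u_i=u_j$ and no other parallel pair. Only the angle between $i$ and $j$ fails to be differentiable there, so its coefficient is zero.

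In case (b), the relation $\sum c_R\,d\theta_R=0$ continues, with oriented angles, to the connected set of $N$-tuples in $\R^3$ with no three points collinear. Let $pqr$ be a face. Put $p$ at distance $\varepsilon$ from an interior point of $qr$, keep the other points generic, and rotate $p$ about the line $qr$. As $\varepsilon\to0$, the rates of change of the angles at $qr,pq,pr$ tend to $\pm(1,-1,-1)$, and all other rates tend to $0$. So $c_{qr}=c_{pq}+c_{pr}$. This equation and its two cyclic permutations force the three coefficients to vanish.
\end{proof}

\begin{lemma}
\label{lem:ridges}
On a connected open set as in Lemma \ref{lem:algebraic}, there is a bijection $R\mapsto R'$ between the ridges of $Q$ and of $Q'=\Phi(Q)$ such that $\theta_{R'}=\theta_R$ and $|R'|=|R|$ identically.
\end{lemma}

\begin{proof}
We use the following consequence of Ax's theorem \cite[Theorem 3]{Ax}. Suppose that analytic functions $t_1,\dots,t_k$ are $\mathbb Q$-linearly independent modulo constants, and that each $e^{it_j}$ is an algebraic function. Then $t_1,\dots,t_k$ are algebraically independent over the field of algebraic functions.

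By Lemma \ref{lem:algebraic}, all of $|R|$, $|R'|$, $e^{i\theta_R}$ and $e^{i\theta_{R'}}$ are algebraic functions of $Q$. Among the angles of both polytopes choose a basis $t_1,\dots,t_k$ of their rational span modulo constants. Each angle is an affine form in the $t_j$. By (\ref{eq:heat}),
\[
\sum_R|R|\Big(\frac{\pi^2}{\theta_R}-\theta_R\Big)=\sum_{R'}|R'|\Big(\frac{\pi^2}{\theta_{R'}}-\theta_{R'}\Big),
\]
and by Ax's theorem this is an identity of rational functions in the indeterminates $t_j$. Lemma \ref{lem:angles} applies to both polytopes, so on each side the affine forms have linearly independent linear parts. Comparing poles gives a bijection with $\theta_{R'}=r_R\theta_R$ and $|R'|=r_R|R|$, for constants $r_R>0$. Comparing the linear terms then gives $r_R|R'|=|R|$. Hence $r_R=1$.
\end{proof}

\subsection{Polytopes with a Given Number of Facets}

Let $Q$ belong to a full family in case (a), with outer unit normals $u_i$. Let $\mathsf G$ be the graph whose nodes are the facets and whose edges are the ridges. Since $Q$ is simple, two facets through a common vertex are adjacent. Let $\mathcal V$ be the Zariski closure of the set of vectors $(c_{ij})=(\langle u_i,u_j\rangle)$, indexed by the edges of $\mathsf G$, as the $u_i$ range over the unit sphere. This variety is irreducible, and any nonempty open subset of the family has Zariski dense image in it.

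\begin{lemma}
\label{lem:signs}
A change of signs $c_{ij}\mapsto\varepsilon_{ij}c_{ij}$ preserves $\mathcal V$ if and only if $\varepsilon_{ij}=\varepsilon_i\varepsilon_j$ for some signs $\varepsilon_i$.
\end{lemma}

\begin{proof}
Such changes come from $u_i\mapsto\varepsilon_iu_i$, so they preserve $\mathcal V$. For the converse, take a two-dimensional face of $Q$. It is the intersection of a set $S$ of $n-2$ facets, and its sides lie on further facets $j_1,\dots,j_k$, in cyclic order, with $k\ge3$. Call $c_{aa'}$ and $c_{aj_l}$, for $a,a'\in S$, the inner coordinates, and put $r_l=c_{j_lj_{l+1}}$.

Split each $u_{j_l}$ into its component in the span of the $u_a$ and its component in the orthogonal plane. This gives
\[
r_l=p_l+q_l\cos\alpha_l,\qquad\sum_l\alpha_l=2\pi,
\]
where the $\alpha_l$ are the exterior angles of the face, and $p_l$ and $q_l^2$ are rational functions of the inner coordinates. The inner coordinates and $\alpha_1,\dots,\alpha_{k-1}$ vary independently. So the projection of $\mathcal V$ to the inner coordinates and the $r_l$ is dense in an irreducible hypersurface, with irreducible equation $f=0$. With the inner coordinates fixed, we have $\sum dr_l/(q_l\sin\alpha_l)=0$. Hence, on the hypersurface,
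\[
\Big(\frac{\partial f/\partial r_1}{\partial f/\partial r_2}\Big)^2=\frac{(r_2-p_2)^2-q_2^2}{(r_1-p_1)^2-q_1^2}.
\]

A sign change preserving $\mathcal V$ sends $f$ to $\pm f$, and so preserves the left side. The right side involves only independent coordinates, so it is preserved as a rational function. Its denominator shows that $p_1$ is multiplied by the same sign as $r_1$. When $c_{aa'}=0$ for all $a\ne a'$, we have $p_1=\sum_{a\in S}c_{aj_1}c_{aj_2}$. Therefore $\varepsilon_{aj_1}\varepsilon_{aj_2}=\varepsilon_{j_1j_2}$ for every $a\in S$.

Any three facets through a vertex occur as such a triple $a,j_1,j_2$. So $\varepsilon$ is a $1$-cocycle on the simplicial $(n-1)$-sphere dual to $\partial Q$. Since $n\ge3$, it is a coboundary.
\end{proof}

\begin{lemma}
\label{lem:simple}
In case (a), the polytopes $Q$ and $Q'$ of Lemma \ref{lem:ridges} are congruent.
\end{lemma}

\begin{proof}
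Since $c_{ij}$ is minus the cosine of a dihedral angle, the bijection of ridges identifies the varieties $\mathcal V$ and $\mathcal V'$. By Lemma \ref{lem:signs}, it carries the cuts of $\mathsf G$ onto the cuts of $\mathsf G'$, and hence cycles onto cycles. Both graphs are $3$-connected by Balinski's theorem. By Whitney's theorem \cite{Whitney}, such a bijection of edges is induced by an isomorphism of graphs. Label the facets of $Q'$ accordingly.

For each vertex $v$ of $Q$ there is now a unique orthogonal map $O_v$ with $O_vu_i=u_i'$ for the $n$ facets through $v$. Go around a two-dimensional face, in the notation of the last proof. The projections of the $u'_{j_l}$ to the plane orthogonal to the $u'_a$ turn through the angles $\pm\alpha_l$, and the signs are the determinants of the maps $O_v$. Thus $\sum\pm\alpha_l\in2\pi\mathbb Z$. For a dense set of $Q$, no proper subset of the $\alpha_l$ has sum $\pi$, and then all the signs agree. The maps at the two ends of an edge agree on $n-1$ independent vectors and have the same determinant, so they are equal. After an isometry we may therefore assume that $u_i'=u_i$ for all $i$.

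Minkowski's theorem \cite{Alexandrov} says that a polytope of dimension at least two is determined up to translation by the normals and volumes of its facets. Corresponding facets of $Q$ and $Q'$ have the same ridge normals and ridge volumes, so they are translates and have equal volumes. A second application shows that $Q'$ is a translate of $Q$. Congruence is a closed condition, so it holds for all $Q$ in the open set.
\end{proof}

\subsection{Convex Triangle Meshes}

\begin{lemma}
\label{lem:mesh}
In case (b), the polytopes $Q$ and $Q'$ of Lemma \ref{lem:ridges} are congruent.
\end{lemma}

\begin{proof}
Here the ridges are the edges, so corresponding edges have equal lengths. By Dehn's infinitesimal rigidity theorem \cite{Alexandrov}, the $3N-6$ edge lengths are local coordinates on a full family. By (\ref{eq:heat}), the two surface areas are equal as functions of these coordinates.

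Each surface area is a sum of Heron's square roots, one for each triple of edges bounding a face. Different triples have different squarefree radicands, so the square roots are linearly independent. Hence the bijection of edges carries faces onto faces, and gives an isomorphism of the dual graphs. A $3$-connected planar graph embeds in the sphere in only one way \cite{Whitney}, so this is an isomorphism of face lattices. Corresponding faces are congruent, and Cauchy's rigidity theorem \cite{Alexandrov} shows that the polytopes are congruent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Within a family, identify the polytopes by the maps that are affine on the simplices of the barycentric subdivision. The Dirichlet form and the $L^2$ product become forms on a fixed space, with coefficients analytic in the parameters. Hence $\Tr\Delta^{-k}$ is real analytic for every $k\ge n$. These traces determine the spectrum.

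Let $\mathcal S$ be a full family and $\mathcal S'$ any family. The isospectral pairs form an analytic subset of $\mathcal S\times\mathcal S'$, which is a countable union of analytic submanifolds \cite{BM}. Remove from $\mathcal S$ the critical values of the projections of these submanifolds, for all $\mathcal S'$. By Sard's theorem the removed set is null. It is a countable union of compact sets, so it is also meagre.

Let $Q$ be a remaining polytope, and let $Q'\in\mathcal S'$ be isospectral to it. The pair is a regular point of one of the projections. So there is an analytic map $\Phi$ near $Q$, with $\Phi(Q)=Q'$, that sends each polytope to an isospectral one. By Lemmas \ref{lem:algebraic}, \ref{lem:ridges}, \ref{lem:simple} and \ref{lem:mesh}, every neighborhood of $Q$ contains a polytope congruent to its image under $\Phi$. Passing to the limit shows that $Q'$ is congruent to $Q$.
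\end{proof}

\section{Future Work}
\label{sec:future}

The bound on the number of facets or vertices of the competitor enters through the dimension count in Lemma \ref{lem:algebraic}. We do not know whether it can be removed, or whether the exceptional set is empty for simplices. The Dirichlet condition supplies the positivity in Lemma \ref{lem:lower}. It would be interesting to find substitutes for that lemma and for Lemma \ref{lem:coercive} that cover the Neumann problem and closed Euclidean polyhedral manifolds of dimension three and higher.

\end{document}
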